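# Umbilical points of 3-dimensional Cauchy-Riemann structures and of 2nd order ordinary differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nonvanishing of Cartan's curvature is shown to obey the parametric h-principle in three settings: CR structures on a closed contact 3-manifold, compact strictly pseudoconvex hypersurfaces in a complex surface, and 2nd order ODEs modulo point transformations. This solves, up to homotopy, the problem of Chern and Moser of finding the compact CR 3-manifolds without umbilical points. On a given contact manifold, the space of such CR structures is weakly homotopy equivalent to the space of all ODE geometries. The only restriction on the link type of a transversally cut umbilical locus is its homology class.

## 1 Introduction

The purpose of this paper is to determine what forces the curvature of two classical geometries to vanish somewhere. One is the geometry of nondegenerate 3-dimensional Cauchy-Riemann (CR) structures. The other is that of 2nd order ODEs considered modulo point transformations.

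E. Cartan [2] attached to every such CR structure a complex relative invariant $\mathcal R$, which vanishes identically exactly when the structure is locally that of the sphere in $\mathbf C^2$. For an equation $y''=Q(x,y,y')$ the same role is played by the two real invariants $w_1,w_2$ of S. Lie and A. Tresse. P. Nurowski and G. Sparling [13] showed that the two geometries obey the same structure equations, and that in both of them these invariants make up the Weyl tensor of a Fefferman metric. We call a point *umbilical* if the curvature vanishes there.

In 1974 S.-S. Chern and J. Moser [4] asked which compact 3-dimensional CR manifolds have no umbilical points; see the survey [5]. Such points must exist on real ellipsoids in $\mathbf C^2$ (X. Huang and S. Ji [12]), on boundaries of complete circular domains (P. Ebenfelt and D. N. Son [6]), and on generic almost circular perturbations of the sphere (Ebenfelt and D. Zaitsev [8]). They are absent from Cartan's nonspherical homogeneous examples, and from the locally homogeneous 3-tori in $\mathbf C^2$ found by Ebenfelt, Son and Zaitsev [7]. The last authors asked whether they can be absent from the boundary of a domain diffeomorphic to the ball. We treat all contact manifolds and all hypersurfaces at once, and show that the only obstructions are topological.

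Section 2 recalls Cartan's curvature and computes how its highest order part changes when an abstract CR structure, or a hypersurface, is deformed.

Section 3 does the same for ODEs and states the results. Theorem 1 determines the weak homotopy type of the space of geometries without umbilical points. Theorem 2 shows that any geometry can be perturbed, in an optimal topology, so that its umbilical locus has any link type allowed by homology. Theorem 3 shows that near a flat geometry with trivial curvature bundle the locus can be any closed set.

Section 4 contains the main construction. Convex integration [11] does not apply directly, because an oscillation in one direction moves the curvature only along a line, and this line may pass through zero. We use two oscillations instead. The first controls the curvature on a fine system of walls, in the spirit of the skeleton arguments of [9]. The second removes the zeros from the cells between the walls. It needs a doubly periodic function whose trace-free Hessian never vanishes. The idea that such functions exist is not ours. It underlies the smooth counterexamples to the Carathéodory and Loewner conjectures announced by L. Alpöge, with credit to J.-P. Smith, and simplified by N. Ando and M. Umehara [1]. Lemma 1 constructs the version we need, valid in both signatures.

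Section 5 applies the theorems to the problem of Chern and Moser, to domains in $\mathbf C^2$ and to Fefferman metrics. Theorem 3 is proved in the Appendix.

*Note on the conventions and the notation*

Everything is smooth, and $N$ is a closed connected 3-manifold. Contact distributions $H$ are cooriented, hence oriented, and $e(H)\in H^2(N,\mathbf Z)$ is the Euler class. We fix a Riemannian metric on $N$. It is used to normalize contact forms and to regard $S^2H^*$ as a subbundle of $S^2T^*N$. For $v\in\mathbf R^2$, the symbols $\min v$ and $\max v$ denote the smaller and the larger component, so that
$$\max(v+v')\ge\min v+\max v'.\tag{1}$$

## 2 3-dimensional CR structures

A nondegenerate CR structure on $N$ is a contact distribution $H=\ker\lambda$ with a complex structure $J$ for which $g=d\lambda(\cdot,J\cdot)$ is positive definite. For given $H$ this is the same as a definite conformal class $[g]$ on $H$.

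Locally there is a 1-form $\mu$, complex linear on $H$, with $d\lambda=i\mu\wedge\bar\mu$. Let $(T,Z,\bar Z)$ be the frame dual to $(\lambda,\mu,\bar\mu)$. The Tanaka-Webster connection form $\omega$, the torsion $A$ and the scalar curvature $W$ are defined by
$$d\mu=\mu\wedge\omega+\bar A\,\lambda\wedge\bar\mu,\qquad \omega+\bar\omega=0,\qquad W=d\omega(Z,\bar Z).$$
By [3, Lemma 2.2], Cartan's invariant is a constant multiple of
$$\mathcal R_{11}=\tfrac16W_{,11}+\tfrac i2WA-A_{,0}-\tfrac{2i}3A_{,\bar11},$$
where the indices $0,1,\bar1$ denote covariant derivatives along $T,Z,\bar Z$. The tensor $\mathcal R_{11}\,\mu^2|_H\otimes\lambda$ does not depend on the choices made.

**Definition 1.** Let $E\subset S^2H^*$ be the bundle of $g$-trace-free forms. The *curvature* of the CR structure is the section $\mathcal R={\rm Re}(\mathcal R_{11}\mu^2)|_H$ of $E$, computed with the normalized contact form. Its zeros are the *umbilical points*.

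Suitably oriented, $E$ has Euler class $2e(H)$.

Put $\gamma=\omega(\bar Z)=d\mu(Z,\bar Z)$. Then $W=Z\gamma+\bar Z\bar\gamma-\omega([Z,\bar Z])$. Since $\omega$ and $A$ depend only on the 1-jet of the coframe,
$$6\mathcal R_{11}=Z^2(Z\gamma+\bar Z\bar\gamma)+(\text{a smooth function of the 3-jet of the coframe}).\tag{2}$$
We apply this to two kinds of deformation, each given by a real function $u$ that is small in $C^2$.

**(A)** Let $s$ be a CR structure, and put $\phi=u_{,11}$. Keeping $\lambda$ fixed, define $s_u$ by
$$\mu_u=(1-|\phi|^2)^{-1/2}(\mu-\bar\phi\,\bar\mu).$$
This structure is independent of the local choice of $\mu$. Its coframe depends on the 2-jet of $u$, so by (2) its curvature depends on the 6-jet and is affine in the sixth derivatives. Modulo lower derivatives, the linearization of $\gamma$ at $u=0$ is $-Z\bar\phi$. That of $6\mathcal R_{11}$ is therefore
$$-Z^2(Z^2\bar\phi+\bar Z^2\phi)\equiv-2Z^4\bar Z^2u.\tag{3}$$

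**(B)** Let $s:N\to X$ be an embedding into a complex surface, with strictly pseudoconvex image. A fixed metric on $X$ gives tubular coordinates $(x,\tau)\in N\times\mathbf R$ near $s(N)$, with $\tau<0$ on the pseudoconvex side. Put $s_u(x)=(x,u(x))$. Its image has the defining function $G=\tau-u(x)$.

In holomorphic coordinates $(z,w)$ with $G_w\ne0$ take
$$\lambda=-i\partial G,\qquad D=\partial_z-\frac{G_z}{G_w}\partial_w,\qquad h=\partial\bar\partial G(D,\bar D),\qquad Z=h^{-1/2}D.$$
The coframe depends on the 2-jet of $G$, and
$$\gamma=-\mu([Z,\bar Z])=-\tfrac12\bar Z\log h-h^{-1}\mu([D,\bar D]).$$
The last term involves only the 2-jet of $G$. Hence (2) gives
$$6\mathcal R_{11}=-G^{(6)}(Z,Z,Z,Z,\bar Z,\bar Z)+(\text{a smooth function of the 5-jet of }G).\tag{4}$$
The curvature is again affine in the sixth derivatives of $u$, and the linearization of (4) has the leading term $Z^4\bar Z^2u$. Normalizing $\lambda$ only multiplies $\mathcal R$ by a positive function of the 1-jet of $u$.

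## 3 Second order ODEs and the flexibility theorems

**Definition 2.** An *ODE geometry* on $(N,H)$ is an ordered pair of line fields with $H=L_1\oplus L_2$.

By [13, Section 3], such a geometry is locally that of an equation $y''=Q(x,y,y')$ modulo point transformations. Here $L_1$ is spanned by $D=\partial_x+p\partial_y+Q\partial_p$ and $L_2$ by $\partial_p$. The basic invariants are
$$w_1=D^2Q_{pp}-4DQ_{py}-Q_pDQ_{pp}+4Q_pQ_{py}-3Q_{pp}Q_y+6Q_{yy},\qquad w_2=Q_{pppp}.$$
Their transformation laws, given there, say that
$$\mathcal R\otimes\lambda=\big(w_1\,dx^2+w_2\,(dp-Q\,dx)^2\big)\big|_H\otimes(dy-p\,dx)$$
is independent of the coordinates.

Let $[g]$ be the split signature conformal class on $H$ with null lines $L_1,L_2$. Then $\mathcal R$ is again a section of the bundle $E$ of trace-free forms, and we again call its zeros umbilical. In this case $E$ is trivial and $2e(H)=0$.

**(C)** Let $s$ be an ODE geometry. Since $H$ is oriented, there is an isomorphism $\iota:L_1\to L_2$. Define $s_u$ by keeping $L_2$ and replacing $L_1$ by the graph of $u\iota$. Locally $Q$ becomes $Q+cu$, with a nowhere zero function $c$. The pair $(w_1,w_2)$ is affine in the fourth derivatives of $u$, and its linearization has the leading term
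$$c\,(D^2\partial_p^2u,\ \partial_p^4u).\tag{5}$$

The following definition isolates what (3), (4) and (5) have in common.

**Definition 3.** Let $E$ be an oriented plane bundle over a manifold $M$, and let $k$ be even. Consider an operator from real functions to sections of $E$, of the local form
$$\mathcal F[u]=\sum_{|I|=k}a_I(x,j^{k-1}u)\,\partial^Iu+a_0(x,j^{k-1}u),$$
with coefficients smooth near the zero jet. Its *symbol* is $\sigma(\xi)=\sum a_I(x,0)\xi^I$. We say that $\mathcal F$ is *of Cartan type* if, at each point $x$,
$$\sigma(\xi)=m(\xi|_H)\,\pi\big((\xi|_H)^2\big),$$
where

- $H\subset T_xM$ is a plane with a nondegenerate form $g\in S^2H^*$,
- $\pi:S^2H^*\to E_x$ is a linear surjection with kernel $\mathbf Rg$,
- $m$ is a homogeneous polynomial on $H^*$ that vanishes only at null covectors.

In each of the cases (A), (B), (C), orthogonal projection in $S^2T^*N$ identifies $E_{s_u}$ with $E_s$ for small $u$. We use it to regard $\mathcal R_{s_u}$ as a section of $E_s$.

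**Proposition 1.** *The operator $\mathcal F_s[u]=\mathcal R_{s_u}$ is of Cartan type, with $k=6$ in cases (A) and (B), and $k=4$ in case (C).*

Indeed, let $\pi$ take the trace-free part. By (3), (4) and (5), $m$ is a nonzero multiple of $|\xi(Z)|^4$ in the first two cases and of $\xi(\partial_p)^2$ in the third. ∎

We can now state the results. Let $\mathcal G$ be one of the following spaces, with the $C^\infty$ topology. The number $r$ is the order of the curvature as a function of $s\in\mathcal G$.

| Case | $\mathcal G$ | $r$ |
|---|---|---|
| (A) | CR structures on $N$ with a given contact distribution | 4 |
| (B) | strictly pseudoconvex embeddings of $N$ into a given complex surface | 6 |
| (C) | ODE geometries on $N$ with a given contact distribution | 4 |

Let $\mathcal G^\circ\subset\mathcal G$ consist of the geometries without umbilical points. Let $\hat{\mathcal G}$ be the space of pairs $(s,e)$, where $s\in\mathcal G$ and $e$ is an arbitrary nowhere vanishing section of $E_s$.

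**Theorem 1.** *The map $\mathcal G^\circ\to\hat{\mathcal G}$, $s\mapsto(s,\mathcal R_s)$, is a weak homotopy equivalence.*

**Theorem 2.** *Let $s\in\mathcal G$ and $0<\alpha<1$. Let $\Gamma\subset N$ be an oriented link, possibly empty, which is transverse to $H_s$ and Poincaré dual to $2e(H_s)$. Then arbitrarily close to $s$ in $C^{r-1,\alpha}$ there are geometries in $\mathcal G$ whose curvature vanishes exactly on $\Gamma$, and vanishes there transversally.*

*In particular, $s$ is a $C^{r-1,\alpha}$ limit of geometries without umbilical points if and only if $2e(H_s)=0$.*

**Theorem 3.** *Suppose that $\mathcal R_s\equiv0$ and $2e(H_s)=0$. Then every closed subset of $N$ is the umbilical locus of geometries in $\mathcal G$ arbitrarily close to $s$ in $C^\infty$.*

**Remark.** Theorem 2 is sharp. The zero set of a transversal section of $E$ is always dual to $2e(H)$, and every link is isotopic to a transverse one [10, Section 3.3]. Also, $C^{r-1,\alpha}$ cannot be replaced by $C^r$. If $\mathcal R_s$ has a transversal zero, it has degree $\pm1$ on the boundary of a small disc through that point. The curvature of every $C^r$-close geometry then vanishes somewhere on this disc.

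## 4 Removing the zeros of the curvature

We begin at a single point, with $E=\mathbf R^2$ and $\sigma=(\sigma_1,\sigma_2)$ a symbol of Cartan type. For covectors $\xi,\eta$, the expression $\sigma(\xi\partial_1+\eta\partial_2)$ is a constant coefficient operator on functions of two variables.

**Lemma 1.** *If $\sigma_1\sigma_2$ takes a negative value, then there are covectors $\xi,\eta$ and a real trigonometric polynomial $F$ on $\mathbf R^2$ such that*
$$\max\big(\sigma(\xi\partial_1+\eta\partial_2)F\big)>0\quad\text{at every point of }\mathbf R^2.$$

*Proof.* It suffices to work with covectors on $H$. Choose a non-null $\xi$ with $\sigma_1(\xi)\sigma_2(\xi)<0$, and a nonzero $\eta$ orthogonal to it. Scale $\eta$ so that $g$ is proportional to $\varepsilon\xi^2+\eta^2$ with $\varepsilon=\pm2$.

Since $\sqrt2$ is irrational, no nonzero integer combination of $\xi$ and $\eta$ is null. So every real trigonometric polynomial $f(x,y)$ of mean zero equals $m(\xi\partial_1+\eta\partial_2)F$ for some real trigonometric polynomial $F$. Then
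$$\sigma(\xi\partial_1+\eta\partial_2)F=a\,\pi(\xi^2)+b\,\pi(2\xi\eta),\qquad a=f_{xx}-\varepsilon f_{yy},\quad b=f_{xy}.$$

The vectors $\pi(\xi^2)$ and $\pi(2\xi\eta)$ form a basis of $\mathbf R^2$. The first has components of opposite signs, so the line it spans meets the closed negative quadrant only at the origin. After replacing $\eta$ by $-\eta$ if necessary, this quadrant lies in $\{b\le-c|a|\}$ for some $c>0$. It remains to find $f$ with $b+c|a|>0$ everywhere.

For small $t>0$ take
$$f=-\sin x+t\Big(\cos x\sin y+\frac{\cos y}{\varepsilon}\Big)+t^2\Big(\frac{\varepsilon-1}4\sin x\cos2y-\frac18\sin2x\sin2y\Big).$$
Then
$$a=\sin x+t\big((\varepsilon-1)\cos x\sin y+\cos y\big)+O(t^2),$$
$$b=-t\sin x\cos y-t^2\big((\varepsilon-1)\cos x\sin y\cos y+\tfrac12\cos2x\cos2y\big),$$
and consequently
$$b+t\,a\cos y=t^2\big(\tfrac12+\sin^2x\cos2y\big)+O(t^3).$$
Let $t\le c$. Where $|\sin x|\le\frac12$ we obtain $b+c|a|\ge t^2/4-O(t^3)$. Elsewhere $b+c|a|\ge c/2-O(t)$. Both bounds are positive for small $t$. ∎

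The oscillation of Lemma 1 can be used only inside one chart, and two overlapping oscillations of this kind may produce new zeros. The next proof arranges that they never overlap.

**Proposition 2.** *Let $\mathcal F$ be of Cartan type on a manifold $M$ without boundary. Let $e$ be a nowhere vanishing section of $E$ that equals $\mathcal F[0]$ outside a compact set $B$. Then there are smooth functions $u_n$, supported in a fixed compact set, such that*

- *$u_n$ is bounded in $C^k$ and tends to zero in $C^{k-1}$,*
- *$\mathcal F[u_n]$ is nowhere a nonpositive multiple of $e$.*

*Proof.* Write $q=\mathcal F[0]$, and let $P$ be the linearization of $\mathcal F$ at zero. Its principal symbol is $\sigma$.

*Step 1: a trivialization.* Choose a frame $\ell,\ell'$ of $E^*$ with $\ell(e)=1$ and $\ell'(e)=0$. At each point the polynomials $\ell\sigma$ and $\ell'\sigma$ are linearly independent, because squares span $S^2H^*$. So $|\ell\sigma/\ell'\sigma|$ is not constant. Hence the numbers $\theta>0$ for which $(\ell\sigma)^2-\theta^2(\ell'\sigma)^2$ takes both signs form a nonempty interval.

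A number that works at one point works at nearby points. A partition of unity therefore gives a smooth function $\theta$ that works everywhere. Trivialize $E$ by $(\ell+\theta\ell',\ell-\theta\ell')$. Now $e=(1,1)$, and $\sigma_1\sigma_2$ takes both signs on every cotangent space.

*Step 2: local data.* Let $x\in B$. Since $\sigma_1\sigma_2$ takes a positive value, there is a sign $\epsilon$ for which the open set $\{\xi:\min(\epsilon\sigma(\xi))>1\}$ is nonempty. This set contains a basis of $T_x^*M$, which we realize as the differentials of coordinates. Since $\sigma_1\sigma_2$ also takes a negative value, Lemma 1 applies at $x$, and we realize its two covectors as the differentials of two functions.

By continuity and compactness, after scaling the trigonometric polynomials, we obtain finitely many relatively compact open sets $U_j$ covering $B$, with the following data. Near $\overline{U_j}$ there are coordinates $\phi_j=(\phi_j^l)$ and a map $\Psi_j$ to $\mathbf R^2$. There are also a sign $\epsilon_j$ and a trigonometric polynomial $F_j$, and
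$$\min\big(\epsilon_j\sigma(d\phi_j^l)\big)\ge1\quad\text{on }U_j,\text{ for all }l,\tag{6}$$
$$\max\big(\sigma(d\Psi_j^1\,\partial_1+d\Psi_j^2\,\partial_2)F_j\big)\ge1\quad\text{on }U_j\times\mathbf R^2.\tag{7}$$
Choose open sets $U_j'\Subset U_j$ that still cover $B$. Choose cutoffs $\chi_j\in C_c^\infty(U_j)$, with values in $[0,1]$, equal to $1$ near $\overline{U_j'}$.

*Step 3: the walls.* For any $\kappa,\Lambda>0$ there is a 1-periodic function $\zeta$ with
$$\zeta^{(k)}\ge-\kappa,\qquad \zeta^{(k)}(0)=\Lambda.$$
To get it, subtract from a narrow periodic bump its mean value, and integrate $k$ times. Put
$$v_n=n^{-k}\sum_{j,l}\epsilon_j\chi_j\,\zeta(n\phi_j^l).\tag{8}$$
These functions are bounded in $C^k$ and are $O(1/n)$ in $C^{k-1}$. Moreover
$$Pv_n=S_n+O(1/n),\qquad S_n=\sum_{j,l}\chi_j\,\zeta^{(k)}(n\phi_j^l)\,\epsilon_j\sigma(d\phi_j^l).\tag{9}$$

By (6), a term of $S_n$ can have a negative component only where $\zeta^{(k)}<0$. Fix $\kappa$ so small that these terms together contribute at least $-\frac14$ to each component. Take $\Lambda=1+\sup|q|$, and define the walls
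$$\Sigma_n=\bigcup_{j,l}\{\chi_j=1,\ n\phi_j^l\in\mathbf Z\}.$$
On $\Sigma_n$, one term of $S_n$ has both components at least $\Lambda$. Outside $B$ we have $q=(1,1)$. So for large $n$ we have $\min(q+Pv_n)>\frac12$ on both of these sets. The set
$$B_n=\{\min(q+Pv_n)\le\tfrac12\}$$
is therefore a compact subset of $B\setminus\Sigma_n$.

A point of $B_n$ lies in some $U_j'$, and so in an open cube of the grid of mesh $1/n$ in the coordinates $\phi_j$. For large $n$ the closure of this cube lies in $\{\chi_j=1\}$, and its boundary lies in $\Sigma_n$. The cube thus meets $B_n$ in a set that is both open and closed in $B_n$. Taking a finite cover by such sets and forming successive differences, we obtain a partition
$$B_n=\bigsqcup_jB_{n,j}$$
into disjoint *compact* sets $B_{n,j}\subset U_j$.

*Step 4: the cells.* Fix a large $n$. Choose cutoffs $\psi_j\in C_c^\infty(U_j)$, with values in $[0,1]$ and disjoint supports, such that $\psi_j=1$ on $B_{n,j}$. Let $\Lambda'=1+\sup_n\sup_M|q+Pv_n|$, which is finite, and put
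$$v'=\Lambda'\,(n')^{-k}\sum_j\psi_j\,F_j(n'\Psi_j).$$
At most one $\psi_j$ is nonzero at any point. So (1) and (7) give, as $n'\to\infty$ with $n$ fixed,
$$\max(q+Pv_n+Pv')\ge\min(q+Pv_n)+\Lambda'\sum_j\psi_j-O(1/n').$$
The right side is at least $\frac12-O(1/n')$, both on $B_n$ and off it.

Every term of the $k$-jet of $v'$ in which a cutoff is differentiated is $O(1/n')$. Hence we can choose $n'$, depending on $n$, so that $\|v'\|_{C^{k-1}}\le1/n$, the norm $\|v'\|_{C^k}$ is bounded independently of $n$, and $u_n=v_n+v'$ satisfies
$$\max(q+Pu_n)\ge\tfrac14\quad\text{on }M.$$

*Step 5: the nonlinear terms.* Since $\mathcal F$ is affine in the derivatives of order $k$,
$$|\mathcal F[u_n]-q-Pu_n|\le C\|u_n\|_{C^{k-1}}\big(1+\|u_n\|_{C^k}\big)\to0.$$
For large $n$ we get $\max\mathcal F[u_n]>0$ everywhere. Such a vector is not a nonpositive multiple of $e=(1,1)$. ∎

By interpolation, the functions $u_n$ also tend to zero in $C^{k-1,\alpha}$ for every $\alpha<1$. In all three cases this implies $s_{u_n}\to s$ in $C^{r-1,\alpha}$.

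*Proof of Theorem 1.* Regard $\mathcal G^\circ$ as a subspace of $\hat{\mathcal G}$. Let $\Delta$ be a closed disc of any dimension, possibly zero. Let $(s_t,e_t)$, $t\in\Delta$, be a family in $\hat{\mathcal G}$ that lies in $\mathcal G^\circ$ over $\partial\Delta$. We must deform it, through such families, into $\mathcal G^\circ$.

After a radial reparametrization, $e_t=\mathcal R_{s_t}$ on a collar of $\partial\Delta$. We may also assume that the family is smooth in $t$. For this, approximate $s_t$ and $e_t$ by smooth families, and interpolate on the collar between the new $e_t$ and the new curvature, which are close there.

On $M=N\times{\rm int}\,\Delta$ consider the operator
$$\mathcal F[u](\cdot,t)=\mathcal F_{s_t}[u(\cdot,t)].$$
In case (C) we choose $\iota$ smoothly in $t$. By Proposition 1 this operator is of Cartan type, with the planes $H_{s_t}\subset TN\subset TM$. The section $e$ equals $\mathcal F[0]$ outside a compact set. Let $u$ be a sufficiently small function given by Proposition 2, and write $u_t=u(\cdot,t)$.

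First deform $s_t$ through $(s_t)_{\tau u_t}$, $0\le\tau\le1$, carrying $e_t$ along by the identification of the bundles. Then deform $e$ to $\mathcal F[u]$ along straight segments. These segments avoid zero, by Proposition 2. Both homotopies are stationary near $\partial\Delta$, and the final family lies in $\mathcal G^\circ$. ∎

*Proof of Theorem 2.* An oriented link is the zero set of a transversal section of some oriented plane bundle, whose Euler class is dual to the link. Such bundles are classified by their Euler classes. So $E_s$ has a transversal section $e$ with zero set $\Gamma$. We first make the curvature agree with $e$ to first order along $\Gamma$.

Near each component of $\Gamma$, trivialize $E_s$ and take tubular coordinates $(t,y)\in S^1\times\mathbf R^2$. Since $\Gamma$ is transverse to $H$, the conormal covectors $\eta=\eta_1dy_1+\eta_2dy_2$ restrict isomorphically onto $H^*$. Thus
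$$\sigma(\eta)=m(\eta)\,\big(\pi_1(\eta^2),\pi_2(\eta^2)\big).$$
The two quadratic forms here have no common nonzero complex root, because $g$ is not a square. Hence $\sigma_1,\sigma_2$ are linearly independent, and so are the four polynomials $\eta_i\sigma_j$.

Homogeneous constant coefficient operators are dual to homogeneous polynomials of the same degree. It follows that $\sigma(\partial_y)$ maps the homogeneous polynomials of degree $k$ onto $\mathbf R^2$, and those of degree $k+1$ onto the linear maps $\mathbf R^2\to\mathbf R^2$. Both maps have right inverses that are smooth in $t$.

Consider $u=p_k(t,y)+p_{k+1}(t,y)$, with $p_i$ homogeneous of degree $i$ in $y$. Its $(k-1)$-jet vanishes on $\Gamma$. Along $\Gamma$ we therefore have
$$\mathcal F_s[u]=\mathcal R_s+\sigma(\partial_y)p_k,$$
$$\partial_{y_i}\mathcal F_s[u]=\partial_{y_i}\sigma(\partial_y)p_{k+1}+(\text{terms independent of }p_{k+1}).$$
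Choosing first $p_k$ and then $p_{k+1}$, we obtain $\mathcal F_s[u]=e+O(|y|^2)$.

Let $\chi$ be a cutoff on $\mathbf R^2$ equal to $1$ near the origin, and replace $u$ by $\chi(y/\tau)u$. As $\tau\to0$ this function is bounded in $C^k$ and is $O(\tau)$ in $C^{k-1}$. So we have a geometry $s'$, as close to $s$ in $C^{r-1,\alpha}$ as we wish, with $\mathcal R_{s'}=e+O(|y|^2)$.

Since $|e|\ge c|y|$ near $\Gamma$, for small $\tau'$ the section
$$e'=e+\chi(y/\tau')(\mathcal R_{s'}-e)$$
vanishes only on $\Gamma$. It equals $\mathcal R_{s'}$ near $\Gamma$. Now apply Proposition 2 to $\mathcal F_{s'}$ and $e'$ on $M=N\setminus\Gamma$. This removes all the other zeros by an arbitrarily $C^{r-1,\alpha}$-small deformation, and changes nothing near $\Gamma$.

For the last assertion take $\Gamma$ empty. Conversely, a geometry close to $s$ has a bundle $E$ isomorphic to $E_s$, so it has umbilical points unless $2e(H_s)=0$. ∎

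## 5 Realification of a CR structure without umbilical points

In [13, Section 4] an ODE is attached to a CR structure with two symmetries, by replacing $i$ with a real constant in a coordinate representation. Without umbilical points there is a different and invariant way to pass from one geometry to the other. The form $\mathcal R$ has one positive and one negative eigenvalue with respect to $g$. Its eigenlines $L_1,L_2$, taken in this order, are the analogues of the principal directions of a surface. They constitute an ODE geometry, which we call the *realification* of the CR structure.

**Corollary 1.** *Let $(N,H)$ be a closed connected contact 3-manifold. Realification is a weak homotopy equivalence from the space of CR structures on $H$ without umbilical points to the space of all ODE geometries on $H$.*

*Both spaces are empty if $2e(H)\ne0$. Otherwise both are weakly homotopy equivalent to $H^1(N,\mathbf Z)\times S^1$.*

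*Proof.* In case (A), a pair $([g],e)\in\hat{\mathcal G}$ is determined by the ordered eigenlines $(L_1,L_2)$ of $e$ and by two arbitrary positive functions. These are $g(v_1,v_1)/g(v_2,v_2)$ and $e(v_1,v_1)$, where $v_i\in L_i$ are unit vectors for the background metric. So the map from $\hat{\mathcal G}$ to the ODE geometries is a homotopy equivalence, and Theorem 1 gives the first statement.

For given $L_1$, the complements $L_2$ form an affine space. Hence the space of ODE geometries is homotopy equivalent to the space of sections of the circle bundle $\mathbf PH$. This bundle has Euler class $2e(H)$. It has sections exactly when it is trivial, and they then form the space $C^\infty(N,S^1)\simeq H^1(N,\mathbf Z)\times S^1$. ∎

**Example.** On $S^3\subset\mathbf C^2$ let $Z=\bar w\partial_z-\bar z\partial_w$. The structures spanned by $Z+t\bar Z$, $0<|t|<1$, are Cartan's homogeneous nonspherical structures, known as the Rossi spheres. Rotating $H$ through an angle $\theta$ rotates their principal directions through $\theta$ and changes $\arg t$ by $\pm2\theta$. So the principal directions go once around $\mathbf PH$ as $t$ goes once around the circle $|t|=\frac12$.

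By Corollary 1, the inclusion of this one circle into the space of all CR structures without umbilical points on the standard contact sphere is a weak homotopy equivalence. In particular, every such structure, embeddable or not, can be deformed to a Rossi sphere without an umbilical point ever appearing.

For a hypersurface $\{G=0\}$ in $\mathbf C^2$, the field $G_w\partial_z-G_z\partial_w$ trivializes $H$. So there is no obstruction at all.

**Corollary 2.** *Every compact connected strictly pseudoconvex hypersurface $N\subset\mathbf C^2$ is a $C^{5,\alpha}$ limit of hypersurfaces without umbilical points. For every null-homologous link in $N$, it is also a $C^{5,\alpha}$ limit of hypersurfaces whose umbilical locus is isotopic to that link. The approximating hypersurfaces can be taken to be components of real algebraic sets.*

*Proof.* Make the link transverse and apply Theorem 2 in case (B). Then approximate a defining function of the resulting hypersurface in $C^7$ by a polynomial. This changes the curvature by a $C^1$-small amount, which preserves a transversal zero set up to isotopy. ∎

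For the round sphere this contains a positive answer to the question of [7], and it realizes every knot and link on the boundary of a strictly convex domain. By Theorem 3, every closed subset of $S^3$ is the umbilical locus of a smooth strictly convex embedding.

**Corollary 3.** *Every closed orientable 3-manifold $N$ carries a nondegenerate CR structure without umbilical points. Moreover, $N\times S^1$ carries a Lorentzian Fefferman metric of Petrov type N at every point, whose principal null congruence is geodesic, shear-free and twisting.*

*Proof.* The manifold $N$ is parallelizable. By the theorem of Lutz and Martinet [10, Section 4.3], every cooriented plane field on it is homotopic to a contact distribution. So there is a contact distribution $H$ that is trivial as a bundle, and Corollary 1 applies.

The Fefferman metric lives on the circle bundle of the canonical bundle, which is then trivial. By [13, Section 2] it is of type N wherever $\mathcal R\ne0$, and its principal null congruence has the stated properties. ∎

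In case (C), Theorem 2 similarly shows that every ODE geometry on $N$ can be perturbed so that $w_1$ and $w_2$ have no common zero. Only the right hand side $Q$ is changed. The associated split signature Fefferman metrics then have nowhere vanishing Weyl tensor.

## 6 Appendix

Here we prove Theorem 3. We repeat the construction of Proposition 2 with frequencies that grow, and amplitudes that decay, near the given closed set $K$.

Choose a nowhere vanishing section of $E_s$, and carry out Steps 1 and 2 for $\mathcal F=\mathcal F_s$ with $B=M=N$. Now $\mathcal F[0]=0$.

Let $d:N\setminus K\to(0,1]$ be a regularized distance [14, Chapter VI], that is, a smooth function comparable to the distance from $K$ with $|\partial^Id|\le C_Id^{1-|I|}$. If $K$ is empty, take $d=1$. The function $\rho=\exp(-1/d)$ satisfies
$$|\partial^I\rho|\le C_I\,\rho\,d^{-2|I|}.$$

Take a cutoff $\beta\in C_c^\infty((\frac18,4))$, with values in $[0,1]$, equal to $1$ on $[\frac14,2]$. For integers $\nu\ge0$ put $\beta_\nu=\beta(2^\nu d)$. At most five of these functions are nonzero at a point, and $d^{-2}$ is comparable to $4^\nu$ on the support of $\beta_\nu$. With the notation of (8) and (9), put
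$$v=\rho\sum_\nu\beta_\nu\,v_{4^\nu n}.$$
Leibniz's rule gives, uniformly on $N\setminus K$,
$$Pv=\rho\Big(\sum_\nu\beta_\nu S_{4^\nu n}+O(1/n)\Big).$$

Choose $\kappa$ so that the negative terms contribute at least $-\frac15$ to each component of each $S_{4^\nu n}$. Take $\Lambda=4$, and choose $0<\delta<\frac12$ so that $\zeta^{(k)}\ge3$ on $[-\delta,\delta]$.

For each pair $(\nu,j)$, consider the closed cubes of the grid of mesh $4^{-\nu}/n$, in the coordinates $\phi_j$, that meet $U_j'\cap\{\frac12\le2^\nu d\le1\}$. Enumerate all these cubes as $C_1,C_2,\dots$. Fix $n$ so large that the following hold.

- Each cube lies in the corresponding set $\{\chi_j=\beta_\nu=1\}$. The cubes thus form a locally finite cover of $N\setminus K$, of bounded multiplicity, in which overlapping cubes have comparable sizes.
- When a cube is identified with $[0,1]^3$, we have $\min Pv\ge\rho$ on its part outside $[\delta,1-\delta]^3$.

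There is also a constant $\Lambda'$ with $|Pv|\le(\Lambda'-1)\rho$ everywhere.

Take $\theta,\tilde\theta\in C_c^\infty((0,1)^3)$, with values in $[0,1]$, such that $\theta=1$ on $[\delta,1-\delta]^3$ and $\tilde\theta=1$ on the support of $\theta$. Let $\theta_i,\tilde\theta_i$ be their copies on $C_i$, and put
$$\psi_i=\theta_i\prod_{i'<i}(1-\tilde\theta_{i'}).$$
At most one $\psi_i$ is nonzero at any point. A point with $\min Pv<\rho$ lies in the central part of every cube containing it, so $\psi_i=1$ there for the first such cube. Moreover $|\partial^I\psi_i|\le C_I\,d^{-2|I|}$, with constants independent of $i$.

Writing $(\nu,j)$ for the pair belonging to $C_i$, put
$$u=v+\Lambda'\rho\sum_i\psi_i\,(4^\nu n')^{-k}F_j(4^\nu n'\Psi_j).$$
By (1) and (7), for a sufficiently large $n'$,
$$\max Pu\ge\min Pv+\Lambda'\rho\sum_i\psi_i-O(\rho/n')\ge\rho/2\quad\text{on }N\setminus K.$$

We also have $|\partial^Iu|\le C_I\,\rho\,d^{2(k-|I|)}$ for all $I$. So $u$ extends by zero to a smooth function on $N$, vanishing to infinite order on $K$, and $|j^ku|\le C\rho$. Since $\mathcal F[0]=0$, Taylor's formula gives
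$$\mathcal F[tu]=t\,Pu+O(t^2\rho^2)\quad\text{on }N\setminus K,$$
while $\mathcal F[tu]=0$ on $K$. For all small $t>0$ the umbilical locus of $s_{tu}$ is therefore exactly $K$, and $s_{tu}\to s$ in $C^\infty$ as $t\to0$. ∎

## References

[1] N. Ando and M. Umehara, A simple construction of smooth counterexamples to the Loewner and Carathéodory conjectures, arXiv:2610.34036.

[2] E. Cartan, Sur la géométrie pseudo-conforme des hypersurfaces de l'espace de deux variables complexes, I, *Ann. Mat. Pura Appl.* 11 (1932) 17–90; II, *Ann. Scuola Norm. Sup. Pisa* 1 (1932) 333–354.

[3] J.-H. Cheng and J. M. Lee, The Burns-Epstein invariant and deformation of CR structures, *Duke Math. J.* 60 (1990) 221–254.

[4] S.-S. Chern and J. K. Moser, Real hypersurfaces in complex manifolds, *Acta Math.* 133 (1974) 219–271.

[5] P. Ebenfelt, The umbilical locus on the boundary of strictly pseudoconvex domains in $\mathbf C^2$, arXiv:1704.03283.

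[6] P. Ebenfelt and D. N. Son, Umbilical points on three dimensional strictly pseudoconvex CR manifolds I: manifolds with U(1)-action, arXiv:1508.02612.

[7] P. Ebenfelt, D. N. Son and D. Zaitsev, A family of compact strictly pseudoconvex hypersurfaces in $\mathbf C^2$ without umbilical points, arXiv:1609.02415.

[8] P. Ebenfelt and D. Zaitsev, Invariants and umbilical points on three dimensional CR manifolds embedded in $\mathbf C^2$, arXiv:1605.08709.

[9] Y. Eliashberg and N. Mishachev, *Introduction to the h-principle*, Amer. Math. Soc., 2002.

[10] H. Geiges, *An introduction to contact topology*, Cambridge Univ. Press, 2008.

[11] M. Gromov, *Partial differential relations*, Springer, 1986.

[12] X. Huang and S. Ji, Every real ellipsoid in $\mathbf C^2$ admits CR umbilical points, *Trans. Amer. Math. Soc.* 359 (2007) 1191–1204.

[13] P. Nurowski and G. A. J. Sparling, 3-dimensional Cauchy-Riemann structures and 2nd order ordinary differential equations, *Class. Quantum Grav.* 20 (2003) 4995–5016, arXiv:math/0306331.

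[14] E. M. Stein, *Singular integrals and differentiability properties of functions*, Princeton Univ. Press, 1970.
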